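\documentclass[11pt]{article}
\usepackage[a4paper, total={16cm, 24cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[round]{natbib}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\alt}{alt}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}

\title{The Optimal Constant in the Beck--Fiala Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In a vector balancing problem, one attaches signs to given vectors so that their sum is small.
The Beck--Fiala theorem says that vectors of $\ell_1$-norm at most $1$ can always be signed so that every coordinate of the sum is at most $2$ in absolute value, and the best constant in this statement has remained unknown.
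We prove that it is $1$.
In the proof, an instance without an integral solution is decomposed into a base part and a rigid residual part, and the possible residual parts are then classified.
We obtain the decomposition from a parity argument of Borsuk--Ulam type.
As a consequence, every set system of degree $t$ has discrepancy at most $t$, and at most $t-1$ if $t\ge4$.
This determines the worst-case discrepancy for degree four, and for signed set systems also for degree five. It improves on the known linear bounds for all $t \ge 4$, and on the recent square-root bounds for small $t$.
We end with examples of two natural variants in which the constant $1$ is not achievable.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Discrepancy theory studies how evenly a collection of objects can be split in two when the split is judged by many criteria at once.
One of its basic tools is the theorem of \citet{BF81}, which bounds the unavoidable imbalance independently of the number of objects and criteria, and whose proof became the model for iterated rounding.
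The theorem contains a constant that lies between $1$ and $2$, and its true value has been open since then.

The input is a matrix $A\in\R^{n\times m}$ whose columns are the objects and whose rows are the criteria. Its \emph{discrepancy} is
\[
\disc(A)=\min_{x\in\{-1,1\}^m}\|Ax\|_\infty .
\]
We call $A$ \emph{normalized} if every column has $\ell_1$-norm at most $1$.
The Beck--Fiala theorem states that normalized matrices have discrepancy at most $2$, and the $1\times1$ matrix $(1)$ shows that no constant below $1$ is possible.
The best-known special case concerns set systems of \emph{degree} $t$, in which each element belongs to at most $t$ sets. Here the elements can be colored red and blue so that, within every set, the two colors differ in number by at most $2t-1$.

Refinements of iterated rounding have changed only the lower-order term. The bound for set systems was reduced to $2t-3$ for $t\ge3$ \citep{BH97}, and for sufficiently large $t$ to $2t-4$ \citep{Helm99} and then $2t-\log^*t$ \citep{Bukh16}.
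Different methods give bounds of order $\sqrt t$, culminating in a recently announced proof of the Koml\'os conjecture \citep{GFL26}.
These bounds are much stronger for large $t$. However, they give no constant below $2$ for normalized matrices, and they do not help for small $t$; see Section~\ref{sec:related}.

In this paper, we prove that every normalized matrix has discrepancy at most $1$ (Theorem~\ref{thm:main}), which determines the constant.
We also describe the matrices responsible for equality.
It follows that set systems of degree $t$ have discrepancy at most $t$, and at most $t-1$ when $t\ge4$ (Theorem~\ref{thm:degree}).
Both bounds extend to \emph{signed} set systems, whose matrices have entries in $\{-1,0,1\}$.
Table~\ref{tab:values} shows the resulting values.

\begin{table}[t]
\centering
\begin{tabular}{lccccc}
\toprule
degree $t$ & 1 & 2 & 3 & 4 & 5\\
\midrule
earlier upper bound for set systems & 1 & 2 & 3 & 5 & 7\\
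worst case for set systems & 1 & 2 & 3 & \textbf{3} & \textbf{3 or 4}\\
worst case for signed set systems & 1 & 2 & 3 & \textbf{3} & \textbf{4}\\
\bottomrule
\end{tabular}
\caption{Discrepancy at small degrees. The bold entries follow from Theorem~\ref{thm:degree}.}
\label{tab:values}
\end{table}

One might hope to reach the constant $1$ by rounding more carefully. The classical proof finds a fractional vector $y\in[-1,1]^m$ with $Ay=0$, freezes its integral coordinates, and rounds the others.
But for some choices of $y$, every rounding has error arbitrarily close to $2$ (Example~\ref{ex:rounding}). An improvement therefore has to control which coordinates are frozen.

Our approach resembles the plan that \citet{BGP26a} used to prove core existence in committee elections with few voters.
They call an instance a \emph{hole} if it is feasible fractionally but not integrally, in reference to the holes of an affine monoid.
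They decompose every hole into an integral \emph{base part} and a \emph{residual part}, and show that the residual part is so constrained that the resulting \emph{minimal holes} can be classified.
In the best case there are none. Otherwise, they repair a minimal hole by weakening the guarantee of a single voter.
Discrepancy has the same shape: if elements are candidates and sets are voters, it measures how well one can round the fractional committee that contains half of every candidate.

One difference is the choice of the base part, which \citeauthor{BGP26a} read off from a given fractional solution.
We use instead that $x$ and $-x$ are equally good signings.
A parity argument then produces a base part for which the residual part has two properties (Theorem~\ref{thm:decomposition}). It has at least as many rows as columns, and each of its rows can be violated \emph{in both directions}.
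A row that can be pushed both above $1$ and below $-1$ has $\ell_1$-mass greater than $1$ in the residual columns.
Since each column supplies mass at most $1$, such a residual part cannot exist, and the theorem follows (Section~\ref{sec:constant}).

If we ask for discrepancy strictly below $1$, the same count becomes an equality and minimal holes do appear.
The triangle and the Fano plane, scaled by $\frac12$ and $\frac13$, are two examples; both configurations also occur among the obstructions in committee elections.
In Section~\ref{sec:holes}, we show that all minimal holes are square and doubly stochastic up to signs, and that it suffices to weaken the guarantee of one row in each of them.
A theorem of \citet{Tho92} on even cycles rules out minimal holes of degree four or more, which gives the bound $t-1$.
Section~\ref{sec:counter} shows where the constant $1$ stops being valid.

\section{Preliminaries}

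Let $N=\{1,\dots,n\}$ and $C=\{1,\dots,m\}$ index the rows and columns of a matrix $A=(a_{ij})$.
A \emph{signing} is a vector $x\in\{-1,1\}^m$, and a \emph{fractional signing} is a vector in $[-1,1]^m$.
A \emph{signed set system of degree $t$} is a matrix with entries in $\{-1,0,1\}$ that has at most $t$ non-zero entries in each column. It is a \emph{set system} if no entry is negative.
In either case, $A/t$ is normalized.

We will need to give different guarantees to different rows.
A \emph{window} is a non-empty interval that is symmetric about $0$; it may be open or closed.
An \emph{instance} $(A,W)$ consists of a matrix and a window $W_i$ for each row $i\in N$.
Row $i$ \emph{overshoots} at $x$ if $(Ax)_i$ is larger than every point of $W_i$, and it \emph{undershoots} at $x$ if $(Ax)_i$ is smaller than every point of $W_i$.
We call $x$ \emph{feasible} if no row overshoots or undershoots.
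The fractional signing $x=0$ is feasible in every instance, which explains the following name.

\begin{definition}[Hole]
An instance $(A,W)$ is a \emph{hole} if it has no feasible signing.
\end{definition}

Given a set of columns $C^0\subseteq C$ and signs $x^0\in\{-1,1\}^{C^0}$, a \emph{completion} of $x^0$ is a signing that agrees with $x^0$ on $C^0$.

\section{From holes to residual parts via parity}\label{sec:decomposition}

We first show that the infeasibility of any hole can be traced to a residual part of a special form. Nothing in this section requires $A$ to be normalized.

\subsection{Decomposing instances}

\begin{theorem}[Decomposition theorem]\label{thm:decomposition}
Let $(A,W)$ be a hole. Then there exist a partition $C=C^0\cup C^r$ with $C^r\ne\emptyset$, signs $x^0\in\{-1,1\}^{C^0}$, and a set of rows $N^r\subseteq N$ such that the following conditions hold:
\begin{enumerate}
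\item[\textup{(D1)}] every row $i\notin N^r$ satisfies $(Ax)_i\in W_i$ for all completions $x$ of $x^0$;
\item[\textup{(D2)}] every row $i\in N^r$ overshoots at some completion of $x^0$ and undershoots at another;
\item[\textup{(D3)}] $|N^r|\ge|C^r|$.
\end{enumerate}
\end{theorem}

We refer to $(C^0,x^0)$ as the \emph{base part}, and to the submatrix with rows $N^r$ and columns $C^r$ as the \emph{residual part}.
We prove the theorem with two lemmas. The first turns a hole without such a decomposition into a certain linear map, and the second shows that no such map exists.

\subsection{Faces and labels}

Fix a hole $(A,W)$; note that $m\ge1$.
A choice of $C^0$ and $x^0$ is the same as a non-empty face $F$ of the cube $[-1,1]^m$. The vertices of $F$ are the completions of $x^0$, and $\dim F=|C\setminus C^0|$.

The \emph{labels} are the symbols $+i$ and $-i$ for $i\in N$. A set of labels is \emph{consistent} if it does not contain two opposite labels.
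For a signing $x$, let
\[
L(x)=\{+i:\text{row $i$ overshoots at $x$}\}\cup\{-i:\text{row $i$ undershoots at $x$}\}.
\]
This set is consistent, and it is non-empty because $(A,W)$ is a hole. Since windows are symmetric, $L(-x)=-L(x)$.
For a face $F$, let $L(F)$ be the union of the sets $L(x)$ over the vertices $x$ of $F$.
We call a non-empty face \emph{paired} if $L(F)=-L(F)$, so that $L(F)$ is a union of pairs $\{+i,-i\}$.
No vertex is paired.
To prove Theorem~\ref{thm:decomposition}, it therefore suffices to find a paired face $F$ with at least $\dim F$ pairs, and to let $N^r$ be the set of rows of these pairs.

We use two vector spaces over the field $\F_2$.

A \emph{face chain} is a formal sum of faces of the cube. We include the whole cube, as well as the empty face, which has dimension $-1$ and no labels.
The boundary $\partial F$ is the sum of the facets of $F$. In particular, the boundary of a vertex is the empty face, and the boundary of the empty face is $0$.
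Let $\nu$ be the linear map that sends each face to its antipodal face.
We have $\partial\partial=0$ and $\partial\nu=\nu\partial$.
Because the cube is convex, its reduced homology vanishes: for $0\le j<m$, every sum of $j$-dimensional faces with boundary $0$ is the boundary of a sum of $(j+1)$-dimensional faces.

A \emph{label chain} is a formal sum of consistent sets of labels, including the empty set.
Here we define $\partial\sigma=\sum_{\lambda\in\sigma}(\sigma\setminus\{\lambda\})$, and $\nu\sigma$ is obtained by negating all labels in $\sigma$.
If $\sigma$ is consistent and $-\lambda\notin\sigma$, we let $\lambda*\sigma$ be $\sigma\cup\{\lambda\}$ if $\lambda\notin\sigma$ and $0$ otherwise, and we extend this operation linearly. Then
\begin{equation}\label{eq:cone}
\partial(\lambda*\sigma)=\sigma+\lambda*\partial\sigma .
\end{equation}
For $\lambda\notin\sigma$, this is the definition of $\partial$. For $\lambda\in\sigma$, the left side is $0$ and the right side is $\sigma+\sigma=0$.

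\begin{lemma}\label{lem:map}
Suppose that every paired face $F$ has fewer than $\dim F$ pairs. Then there is a linear map $\varphi$ from face chains to label chains such that
\begin{enumerate}
\item[\textup{(i)}] $\varphi$ sends the empty face to the empty set, and each $\varphi(F)$ is a sum of consistent subsets of $L(F)$ of size $\dim F+1$;
\item[\textup{(ii)}] $\partial\varphi=\varphi\partial$;
\item[\textup{(iii)}] $\nu\varphi=\varphi\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
We define $\varphi$ by induction on the dimension, starting with the empty face.
Let $F$ have dimension $d\ge0$, and put $z=\varphi(\partial F)$.
Every facet $F'$ of $F$ satisfies $L(F')\subseteq L(F)$, so $z$ is a sum of consistent subsets of $L(F)$ of size $d$.
By (ii) for the facets, $\partial z=\varphi(\partial\partial F)=0$.

First, suppose that $F$ is paired. Since $L(F)$ has fewer than $d$ pairs, it has no consistent subset of size $d$. Hence $z=0$. We set $\varphi(F)=0$, which satisfies (i) and (ii).

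Second, suppose that $F$ is not paired. Among the labels $\lambda\in L(F)$ with $-\lambda\notin L(F)$, let $\lambda_F$ be the one with the smallest row index.
We set $\varphi(F)=\lambda_F*z$. This is well-defined and satisfies (i). By \eqref{eq:cone},
\[
\partial\varphi(F)=z+\lambda_F*\partial z=z=\varphi(\partial F),
\]
which is (ii).

For (iii), note that $L(\nu F)=-L(F)$. If $F$ is paired, then so is $\nu F$, and both are mapped to $0$.
Otherwise, $\lambda_{\nu F}=-\lambda_F$, and (iii) for the facets gives $\varphi(\nu F)=(-\lambda_F)*\nu z=\nu\varphi(F)$.
\end{proof}

The second lemma is a version of the Borsuk--Ulam theorem for chains. The statement and its proof, which counts the alternating sets of \citet{Fan52}, are standard \citep[see, e.g.,][]{Zie02}. We include the proof for completeness.

\begin{lemma}\label{lem:nomap}
No linear map $\varphi$ satisfies conditions \textup{(i)--(iii)}.
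\end{lemma}

\begin{proof}
List the labels of a non-empty consistent set $\sigma$ by increasing row index. Put $\alt(\sigma)=1$ if their signs read $+,-,+,-,\dots$, and $\alt(\sigma)=0$ otherwise. Extend $\alt$ linearly. We claim that
\begin{equation}\label{eq:fan}
\alt(\partial\sigma)=\alt(\sigma)+\alt(\nu\sigma)\qquad\text{whenever }|\sigma|\ge2 .
\end{equation}
If the signs of $\sigma$ alternate, then the right side is $1$, and exactly one deletion leaves the pattern $+,-,+,\dots$: we must delete the last label if $\sigma$ starts with $+$, and the first label otherwise.
If the signs do not alternate, then the right side is $0$, and two consecutive labels have the same sign. A deletion that leaves an alternating pattern must remove one of these two, and both choices leave the same pattern. Thus, the left side is $0$ as well.

Next, we construct face chains $h_0,\dots,h_m$, where $h_j$ is a sum of $j$-dimensional faces, such that $g_j:=h_j+\nu h_j$ satisfies $\partial g_j=0$ for all $j$ and $\partial h_j=g_{j-1}$ for $j\ge1$.
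Let $h_0$ be any vertex. Then $g_0$ is a sum of two vertices, so $\partial g_0=0$.
For $1\le j\le m$, a chain $h_j$ with $\partial h_j=g_{j-1}$ exists because $\partial g_{j-1}=0$. It satisfies $\partial g_j=g_{j-1}+\nu g_{j-1}=0$.

Now suppose that $\varphi$ exists, and let $\alpha_j=\alt(\varphi(g_j))$.
By (i) and (ii), $\varphi(h_0)$ is a sum of singletons whose boundary is the empty set, so it has an odd number of terms. Exactly one of $\{\lambda\}$ and $\{-\lambda\}$ is counted by $\alt$, and hence $\alpha_0=1$ by (iii).
For $1\le j\le m$, conditions (i)--(iii) and \eqref{eq:fan} give
\[
\alpha_j=\alt(\varphi(h_j))+\alt(\nu\varphi(h_j))=\alt(\partial\varphi(h_j))=\alt(\varphi(g_{j-1}))=\alpha_{j-1}.
\]
Therefore, $\alpha_m=1$. But the only $m$-dimensional face is the whole cube, which is fixed by $\nu$. Thus $g_m=0$ and $\alpha_m=0$, a contradiction.
\end{proof}

By Lemmas~\ref{lem:map} and~\ref{lem:nomap}, some paired face $F$ has at least $\dim F$ pairs. This proves Theorem~\ref{thm:decomposition}.

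\section{The optimal constant}\label{sec:constant}

We can now determine the constant in the Beck--Fiala theorem.

\begin{theorem}\label{thm:main}
If every column of a real matrix $A$ has $\ell_1$-norm at most $1$, then there is a signing $x$ with $\|Ax\|_\infty\le1$. The constant $1$ is best possible.
\end{theorem}

The proof compares the mass that the residual rows need with the mass that the residual columns have.
For a decomposition from Theorem~\ref{thm:decomposition} and a row $i$, define the \emph{offset} and the \emph{residual mass} by
\[
s_i=\sum_{j\in C^0}a_{ij}x^0_j
\qquad\text{and}\qquad
w_i=\sum_{j\in C^r}|a_{ij}| .
\]

\begin{lemma}\label{lem:mass}
Let $i\in N^r$. If $W_i=[-1,1]$, then $w_i>1+|s_i|$. If $W_i=(-1,1)$, then $w_i\ge1+|s_i|$. Moreover, if $A$ is normalized, then
\begin{equation}\label{eq:count}
\sum_{i\in N^r}w_i\;\le\;|C^r|\;\le\;|N^r| .
\end{equation}
\end{lemma}

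\begin{proof}
Every completion $x$ of $x^0$ satisfies $s_i-w_i\le(Ax)_i\le s_i+w_i$.
For the closed window, (D2) thus gives $s_i+w_i>1$ and $s_i-w_i<-1$. For the open window, it gives the same inequalities in weak form. This proves the first two claims.
The first inequality in \eqref{eq:count} holds because each column in $C^r$ contributes at most $1$ to the sum, and the second is (D3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Give every row the window $[-1,1]$, and assume for a contradiction that this instance is a hole. Take a decomposition from Theorem~\ref{thm:decomposition}.
The set $N^r$ is non-empty by (D3), and each of its rows has $w_i>1$ by Lemma~\ref{lem:mass}. Hence $\sum_{i\in N^r}w_i>|N^r|$, contradicting \eqref{eq:count}.
The matrix $(1)$ has discrepancy $1$.
\end{proof}

By scaling rows, we also get individual guarantees. If $D_1,\dots,D_n>0$ satisfy $\sum_i|a_{ij}|/D_i\le1$ for every column $j$, then some signing has $|(Ax)_i|\le D_i$ for all $i\in N$.

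\section{Minimal holes and set systems of degree $t\ge4$}\label{sec:holes}

Theorem~\ref{thm:main} implies that signed set systems of degree $t$ have discrepancy at most $t$. For small $t$, this cannot be improved.

\begin{example}[Triangle and Fano plane]\label{ex:tight}
The set system $\{12,13,23\}$ has degree $2$. Two of its three elements receive the same sign, so its discrepancy is $2$.
The Fano plane $\{123,145,167,246,257,347,356\}$ has degree $3$. In any signing, some four points have the same sign. Four points that contain no line form the complement of a line, and any five points contain a line. So some line is monochromatic, and the discrepancy is $3$. \qed
\end{example}

We now show that equality in Theorem~\ref{thm:main} is always caused by configurations of this kind.

\subsection{Repairing minimal holes}

\begin{definition}[Minimal hole]
A square matrix $B$ is a \emph{minimal hole} if
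\begin{enumerate}
\item[(R1)] every row and every column of $B$ has $\ell_1$-norm exactly $1$,
\item[(R2)] the bipartite graph that joins row $i$ to column $j$ whenever $b_{ij}\ne0$ is connected, and
\item[(R3)] $\disc(B)=1$.
\end{enumerate}
\end{definition}

Under (R1), we have $|(Bz)_i|<1$ exactly if the terms $b_{ij}z_j$ of row $i$ include both a positive and a negative one. The two set systems in Example~\ref{ex:tight}, divided by their degrees, are minimal holes.

The next theorem says that a strict inequality can be achieved in all rows, except for one row of our choice in each minimal hole.

\begin{theorem}\label{thm:repair}
Let $A$ be normalized, and let $Z\subseteq N$ contain at least one row of every submatrix of $A$ that is a minimal hole. Then there is a signing $x$ with $|(Ax)_i|\le1$ for all $i\in Z$ and $|(Ax)_i|<1$ for all $i\notin Z$.
\end{theorem}

\begin{proof}
Give the rows in $Z$ the window $[-1,1]$ and all other rows the window $(-1,1)$. Assume for a contradiction that this instance is a hole, and take a decomposition from Theorem~\ref{thm:decomposition}.

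By Lemma~\ref{lem:mass}, we have $w_i\ge1$ for all $i\in N^r$, so both inequalities in \eqref{eq:count} are equalities.
Hence, every column of the residual part has $\ell_1$-norm $1$, and every row $i\in N^r$ has $w_i=1$. Using Lemma~\ref{lem:mass} again, every $i\in N^r$ satisfies $s_i=0$ and $i\notin Z$.

Split the residual part into blocks according to the connected components of its bipartite graph.
Each block satisfies (R1) and (R2), and it is square because its total mass equals both its number of rows and its number of columns.
Since its rows avoid $Z$, it is not a minimal hole, so its discrepancy is less than $1$.
Complete $x^0$ by using an optimal signing on each block.
As the offsets are zero, every row in $N^r$ then lies in its window. The other rows lie in their windows by (D1). This signing is feasible, a contradiction.
\end{proof}

\begin{corollary}\label{cor:extremal}
A normalized matrix has a submatrix of discrepancy $1$ if and only if it has a submatrix that is a minimal hole.
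\end{corollary}

\begin{proof}
A minimal hole has discrepancy $1$. If there is none, apply Theorem~\ref{thm:repair} with $Z=\emptyset$ to each submatrix.
\end{proof}

\subsection{The structure of minimal holes}

To rule out minimal holes, we use the classical connection between two-colorings of square systems and even directed cycles \citep{Sey74,KLM84}, together with the following result. Digraphs have no loops or parallel arcs, but may have two opposite arcs.

\begin{theorem}[\citealp{Tho92}]\label{thm:thomassen}
Let $G$ be a strongly connected digraph in which every vertex has indegree and outdegree at least $3$. For every assignment of weights $0$ and $1$ to the arcs, $G$ has a directed cycle of even total weight.
\end{theorem}

\begin{proposition}\label{prop:structure}
Every minimal hole is non-singular and has a row or a column with at most three non-zero entries.
\end{proposition}

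\begin{proof}
Let $B$ be a minimal hole. The matrix $(|b_{ij}|)$ is doubly stochastic, so by Birkhoff's theorem, its support contains that of a permutation matrix.
After permuting columns and negating rows, which affects neither the hypothesis nor the conclusion, we may assume that $b_{jj}>0$ for all $j$.

Let $G$ be the digraph with an arc $j\to\ell$ whenever $j\ne\ell$ and $b_{j\ell}\ne0$. Give this arc weight $1$ if $b_{j\ell}>0$, and weight $0$ otherwise.
By (R1), the values $|b_{j\ell}|$ form a positive circulation on $G$, so every arc lies on a directed cycle. Together with (R2), this shows that $G$ is strongly connected.

Given signs $z_j$ and $z_\ell$, call the arc $j\to\ell$ \emph{cancelling} if $b_{jj}z_j$ and $b_{j\ell}z_\ell$ have opposite signs.
This means that $z_j=-z_\ell$ if the arc has weight $1$, and that $z_j=z_\ell$ if it has weight $0$.
Thus, all arcs of a directed cycle can be made cancelling if and only if the cycle has even weight.

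We claim that $G$ has no directed cycle of even weight. Otherwise, choose signs on such a cycle so that all its arcs are cancelling.
Go through the remaining vertices in order of increasing directed distance to the cycle. Each has an arc to a vertex that already has a sign, and we choose its sign so that this arc is cancelling.
In the end, every vertex is the tail of a cancelling arc, so every row has terms of both signs. Hence $\|Bz\|_\infty<1$, contradicting (R3).

By the claim and Theorem~\ref{thm:thomassen}, some vertex of $G$ has indegree or outdegree at most $2$. The corresponding column or row has at most three non-zero entries.

Finally, suppose that $By=0$ for some $y\ne0$. Let $S=\{j:y_j\ne0\}$, and let $z_j$ be the sign of $y_j$ for $j\in S$.
For each $j\in S$, the non-zero term $b_{jj}y_j$ of row $j$ must be offset by a term $b_{j\ell}y_\ell$ of the opposite sign. So $j$ has a cancelling arc to another vertex of $S$.
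Following these arcs, we find a directed cycle of cancelling arcs. It has even weight, contradicting the claim.
\end{proof}

\subsection{Consequences for set systems}

\begin{theorem}\label{thm:degree}
Every signed set system of degree $t\ge1$ has discrepancy at most $t$. If $t\ge4$, it has discrepancy at most $t-1$.
\end{theorem}

\begin{proof}
The first statement is Theorem~\ref{thm:main} applied to $A/t$.
By (R1) and Proposition~\ref{prop:structure}, every minimal hole has an entry of absolute value at least $\frac13$.
For $t\ge4$, the matrix $A/t$ has no such entry. Theorem~\ref{thm:repair} with $Z=\emptyset$ then gives $\disc(A)<t$, and $\disc(A)$ is an integer.
\end{proof}

The same proof shows that $\disc(A)<1$ for every normalized matrix whose entries have absolute value less than $\frac13$. The Fano plane shows that this threshold is sharp.

\begin{corollary}\label{cor:values}
The largest discrepancy of a set system of degree $4$ is exactly $3$, and the same holds for signed set systems. The largest discrepancy of a signed set system of degree $5$ is exactly $4$.
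\end{corollary}

\begin{proof}
The upper bounds are given by Theorem~\ref{thm:degree}, and the Fano plane has discrepancy $3$.
For degree $5$, we use that there is an unsatisfiable CNF formula in which every clause has exactly four distinct variables and every variable occurs in at most five clauses \citep{Str94,HS05}.
Form the matrix with a row for each clause and a column for each variable, with entry $1$ for a positive and $-1$ for a negative occurrence.
Every signing, read as a truth assignment, falsifies some clause, and the row of this clause has sum $-4$.
\end{proof}

Non-singularity excludes minimal holes in another natural setting. It is well known that a finite set of points in the plane can be two-colored so that each horizontal and each vertical line is balanced up to one point. In three dimensions, the general bound $2t-3$ gives an imbalance of $3$ \citep{BH97,Bie02}. We obtain the optimal value.

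\begin{corollary}\label{cor:lines}
Every finite set of points in $\R^3$ can be colored red and blue so that, on each axis-parallel line, the numbers of red and blue points differ by at most $2$. The bound $2$ is best possible.
\end{corollary}

\begin{proof}
Let $A$ be the line--point incidence matrix, which has degree $3$, and suppose that a submatrix $B$ of $A/3$ is a minimal hole.
By (R1), each column of $B$ has exactly one non-zero entry among the rows of each direction.
So the rows of the first direction and the rows of the second direction have the same sum $(\frac13,\dots,\frac13)$, and $B$ is singular. This contradicts Proposition~\ref{prop:structure}.
Theorem~\ref{thm:repair} with $Z=\emptyset$ gives $\disc(A)\le2$.

For the lower bound, take the seven points
\[
(0,0,0),\ (1,0,0),\ (1,1,0),\ (2,1,0),\ (2,1,1),\ (0,1,1),\ (0,0,1).
\]
Any two cyclically consecutive points lie on an axis-parallel line that contains no other point of the list. Since seven is odd, two such points have the same color.
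\end{proof}

\section{Counterexamples beyond the symmetric setting}\label{sec:counter}

The Beck--Fiala argument can round any fractional signing with error at most $2$, while our proof only rounds the center of the cube. We show that this restriction is necessary, and that Theorem~\ref{thm:main} does not extend to partial sums either.

\subsection{Rounding a given fractional signing}

\begin{example}[Prescribed base part]\label{ex:rounding}
Fix $0<\delta<1$ and an integer $q\ge2/\delta^2$. Use rows $0,1,\dots,q$ with unit vectors $e_0,\dots,e_q$. For $j=1,\dots,q$, take the two columns
\[
v_j=(1-\delta)e_j+\delta e_0
\qquad\text{and}\qquad
v'_j=(1-\delta)v_j .
\]
The resulting matrix $A$ is normalized. The fractional signing $y$ that assigns $-(1-\delta)$ to every $v_j$ and $1$ to every $v'_j$ satisfies $Ay=0$.

Consider a signing $x$ that keeps the integral coordinates of $y$.
If some $v_j$ receives the sign $1$, then row $j$ has sum $(1-\delta)(2-\delta)\ge2-3\delta$. Otherwise, row $0$ has sum $-q\delta^2\le-2$.
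Thus, $\|Ax\|_\infty\ge2-3\delta$. \qed
\end{example}

Deleting the columns $v'_j$ gives a fractional signing $y$ with $\|A(x-y)\|_\infty\ge2-3\delta$ for \emph{all} signings $x$. So the constant $2$ is optimal for arbitrary starting points.

\subsection{Partial sums}

\begin{example}[Prefixes]\label{ex:prefix}
Consider the columns $(1,0)$, $(0,1)$, $(\frac14,\frac14)$, $(\frac12,-\frac12)$ in this order, and suppose that we want all signed partial sums to lie in $[-1,1]^2$.
After two steps, both coordinates have absolute value $1$. The third step must reduce both, so the third partial sum is $\pm(\frac34,\frac34)$.
With either sign, the fourth column then moves one coordinate to absolute value $\frac54$. \qed
\end{example}

\section{Related work}\label{sec:related}

\paragraph{Bounds that are linear in the degree.}
The bounds of \citet{BH97}, \citet{Helm99}, and \citet{Bukh16} refine the floating-color algorithm of \citet{BF81} and keep its leading term $2t$.
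\citet{Bie02} also prove the bound $2t-3$ and study more than two colors.
We are not aware of an earlier bound $2-\varepsilon$, for a fixed $\varepsilon>0$, that holds for all normalized matrices.

\paragraph{Square-root bounds.}
\citet{BF81} conjectured that set systems of degree $t$ have discrepancy $O(\sqrt t)$. This is implied by the Koml\'os conjecture, which asks for a constant $K$ bounding the discrepancy of all matrices whose columns have $\ell_2$-norm at most $1$.
\citet{Ban98} proved the bound $O(\sqrt{t\log m})$, and \citet{BJ25} obtained $O(\sqrt t)$ when $t$ is at least polylogarithmic in $m$.
\citet{GFL26} announced a proof of the Koml\'os conjecture with $K=3\sqrt{2\pi}$.
Our bound $t-1$ is strictly better than $\lfloor K\sqrt t\rfloor$ for $4\le t\le K^2$, which for this value of $K$ means $t\le56$. We claim no improvement for large $t$.
Improvements of $K$ shorten this range, but $K\ge1+\sqrt2$ is necessary \citep{Kun23}. Hence, no value of $K$ can yield a constant below $2$ in Theorem~\ref{thm:main}, or the upper bounds in Corollary~\ref{cor:values}.

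\paragraph{Holes and residual parts.}
The strategy of splitting a hole into a base part and a residual part and classifying minimal holes also appears in \citet{BGP26a}. The idea of repairing each at a single row is due to them, as is most of our terminology. We do not use their theorems.
Their reduction uses linear dependence to obtain a residual part with at most as many candidates as voters. Condition (D3) is the analogous inequality, and the two-sided condition (D2) is what saves the factor $2$.
The core existence problem that motivated their work has since been solved in general by other means \citep{BGP26b}.

\paragraph{Parity arguments and even cycles.}
Lemma~\ref{lem:nomap} belongs to the family of combinatorial Borsuk--Ulam theorems that goes back to \citet{Tuc46} and \citet{Fan52}; see \citet{Zie02} for the use of chain maps.
Lemma~\ref{lem:map} is an explicit carrier construction, in which some carriers are not contractible but have too small a dimension to matter.
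The argument in Proposition~\ref{prop:structure} is the usual one for critical square hypergraphs \citep{Sey74} and sign-nonsingular matrices \citep{KLM84}.
\citet{Tho92} deduced from his theorem that $t$-uniform $t$-regular hypergraphs are two-colorable for $t\ge4$. Theorem~\ref{thm:degree} extends this to sets of arbitrary sizes.

\section{Conclusion}

The optimal constant in the Beck--Fiala theorem is $1$, and the matrices that attain it can be located precisely:
\begin{quote}
A normalized matrix has discrepancy less than $1$ unless it contains a non-singular square submatrix that is doubly stochastic up to signs and has a row or column with at most three non-zero entries.
\end{quote}

Our proof does not give a polynomial-time algorithm, and it would be interesting to know whether a signing with $\|Ax\|_\infty\le1$ can be found efficiently.
For set systems, the first undetermined case is degree $5$, where the worst-case discrepancy is $3$ or $4$.
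Theorem~\ref{thm:decomposition} applies to windows of any size, so further bounds for small degrees could come from classifying its residual parts. Below $t-1$, however, these need not be square and can have non-zero offsets, so additional ideas will be needed.

\end{document}
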